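\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbE}{{\mathbb{E}}}
\newcommand{\calA}{{\mathcal{A}}}
\newcommand{\calB}{{\mathcal{B}}}
\newcommand{\veps}{\varepsilon}
\newcommand{\Ps}{P_{\mathrm{s}}}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}
\title[Ballistic motion and singular spectrum]{Ballistic motion without absolutely continuous spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that ballistic motion does not imply absolutely continuous spectrum. For sparse decaying potentials on $\bbZ$ with purely singular continuous spectrum in $(-2,2)$, the asymptotic speed exists and is given by the free formula. For ergodic potentials on $\bbZ^d$, in any dimension, the implication does hold: the asymptotic velocity vanishes on the singular subspace, and its mean size is determined by the number of absolutely continuous channels per unit area.
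\end{abstract}
\maketitle

\section{Introduction}

The relation between the spectral type of a Schr\"odinger operator and the rate at which its wave packets spread has been studied for several decades (see \cite{dmy,djls,guarneri,kl,last,simon,tch} and the references there). The fastest possible spreading is ballistic, with distance growing linearly in time. It has been established for periodic potentials \cite{ak,dly}, for classes of limit-periodic and quasi-periodic potentials \cite{fillman,gk,klss}, and for potentials of size $o(1/|x|)$ \cite{dz}. In all these cases the motion takes place in the absolutely continuous subspace.

It is natural to ask whether this has to be so. Simon \cite{simon} proved in 1990 that pure point spectrum excludes ballistic motion (see \cite{cfv} for a recent unitary version). His theorem leaves open the case of singular continuous spectrum. It is known that singular spectrum allows almost ballistic motion along a sequence of times \cite{djls,last,tch}. Moreover, on the line, a spectral measure of Hausdorff dimension one forces the time-averaged mean square displacement to exceed $t^{2-\veps}$ for every $\veps>0$ \cite{guarneri,last}; see also \cite{kl}. These results do not decide whether growth of order $t^2$ at all large times is possible without absolutely continuous spectrum, and we know of no earlier work that does.

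This paper answers the question. For general potentials such growth is possible, and the sparse potentials used by Breuer \cite{breuer} and by Breuer and Weissman \cite{bw} to separate level repulsion from absolute continuity provide examples. For ergodic potentials it is impossible, in every dimension.

We work with operators
\[
H=\Delta+V,\qquad (\Delta\psi)(x)=\sum_{|y-x|=1}\psi(y),
\]
on $\ell^2(\bbZ^d)$, where $V$ is real and bounded. Let $X_k$ be multiplication by the coordinate $x_k$, and write $X=X_1$. For an operator $A$ we put $A(t)=e^{itH}Ae^{-itH}$. The projections onto the singular and absolutely continuous subspaces of $H$ are denoted by $\Ps$ and $P_{\mathrm{ac}}$.

\begin{definition}
The \emph{mean square displacement} of a finitely supported vector $\psi$ is
\[
M_\psi(t)=\sum_{k=1}^d\|X_ke^{-itH}\psi\|^2 .
\]
We call $\psi$ \emph{ballistic} if $\liminf_{t\to\infty}t^{-2}M_\psi(t)>0$.
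\end{definition}

No average over time is taken in this definition. The spectral information about our examples comes from the following result of Kiselev, Last and Simon, which extends work of Pearson \cite{pearson}.

\begin{theorem}[Theorem 1.7 of \cite{kls}]\label{thm:kls}
Let $N_n$ be increasing positive integers and $\lambda_n$ real numbers such that
\begin{equation}\label{eq:pearson}
\frac{N_n}{N_{n+1}}\to0,\qquad \lambda_n\to0,\qquad \sum_n\lambda_n^2=\infty .
\end{equation}
The discrete half-line Schr\"odinger operator whose potential equals $\lambda_n$ at $N_n$, and vanishes elsewhere, has purely singular continuous spectrum in $(-2,2)$.
\end{theorem}

A free particle on $\bbZ$ with energy $E\in(-2,2)$ moves at speed $w(E)=\sqrt{4-E^2}$. We set $w=0$ outside $(-2,2)$. Our first result says that this formula survives a class of perturbations that is large enough to destroy the absolutely continuous spectrum.

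\begin{theorem}\label{thm:main}
Let $d=1$ and suppose that
\begin{equation}\label{eq:hyp}
\sum_{|x|\le L}|xV(x)|=o(L),\qquad L\to\infty .
\end{equation}
Then $H$ has no eigenvalues in $(-2,2)$, and for every $\psi$ in the domain of $X$,
\begin{equation}\label{eq:speed}
\lim_{t\to\infty}\frac1t\,e^{itH}|X|e^{-itH}\psi=w(H)\psi
\end{equation}
in norm.
\end{theorem}

\begin{corollary}\label{cor:example}
For every $d\ge1$ there is a bounded potential on $\bbZ^d$ such that $H$ has no absolutely continuous spectrum, while $\lim_{t\to\infty}t^{-2}M_\psi(t)$ exists and is positive for every finitely supported $\psi\ne0$.

For $d=1$ one may take $V(\pm N_n)=\lambda_n$ and $V=0$ elsewhere, with any sequences satisfying \eqref{eq:pearson}. The spectrum in $(-2,2)$ is then purely singular continuous.
\end{corollary}

\begin{proof}
Let $d=1$. By \eqref{eq:pearson}, $\sum_{N_n\le L}N_n|\lambda_n|=o(L)$, so Theorem \ref{thm:main} applies. Removing the site $0$ is a finite rank perturbation which leaves two copies of the operator in Theorem \ref{thm:kls}. Hence $H$ has no absolutely continuous spectrum, and its spectrum in $(-2,2)$ is purely singular continuous.

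By \eqref{eq:speed}, $t^{-2}M_\psi(t)\to\|w(H)\psi\|^2$. The restrictions of $H$ to even and to odd sequences are Jacobi matrices with essential spectrum $[-2,2]$ and cyclic vectors $\delta_0$ and $\delta_1-\delta_{-1}$. The even and odd parts of $\psi$ are polynomials in $H$ applied to these vectors. Both spectral measures have support containing $[-2,2]$, so $w(H)\psi\neq0$.

For $d\ge2$, let $H_1$ be the operator just discussed. Let $H_2$ be a bounded Schr\"odinger operator on $\bbZ^{d-1}$ with pure point spectrum, for instance a tensor sum of typical one-dimensional Anderson operators \cite{ks}. Then $H=H_1\otimes1+1\otimes H_2$ is a direct sum of copies of $H_1$ shifted by constants, so its spectrum is singular. The coordinates $x_2,\dots,x_d$ contribute $o(t^2)$ to $M_\psi(t)$, by Simon's theorem for $H_2$. Thus $t^{-2}M_\psi(t)\to\sum_{y\in\bbZ^{d-1}}\|w(H_1)\psi(\cdot,y)\|^2>0$.
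\end{proof}

\begin{remark}
An explicit example is $V(\pm n!)=n^{-1/2}$.
\end{remark}

We turn to ergodic potentials, $V_\omega(x)=\mathcal V(T_x\omega)$, where $\mathcal V$ is a bounded real measurable function on a probability space and $T$ is an ergodic measure-preserving action of $\bbZ^d$. We usually omit $\omega$. In this setting Simon's theorem extends to the whole singular spectrum.

\begin{theorem}\label{thm:ergodic}
Let $V$ be an ergodic potential on $\bbZ^d$, $d\geq 1$. Almost surely there are bounded self-adjoint operators $Q_1,\dots,Q_d$, commuting with $H$, such that $t^{-1}X_k(t)\psi\to Q_k\psi$ as $t\to\pm\infty$ for all $\psi$ in the domain of $X_k$, and
\[
Q_k\Ps=0 .
\]
In particular, $t^{-2}M_\psi(t)\to\sum_k\|Q_kP_{\mathrm{ac}}\psi\|^2$ for all finitely supported $\psi$.
\end{theorem}

\begin{remark}
The existence of the limit is a direct application of Lance's ergodic theorem \cite{lance}. The new assertion is $Q_k\Ps=0$. It gives $M_\psi(t)=o(t^2)$ whenever the spectrum is singular. Last's almost Mathieu examples \cite{last} show that the exponent $2$ cannot be lowered here.
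\end{remark}

In higher dimensions, absolutely continuous spectrum need not produce ballistic motion \cite{bsb}. Our last theorem identifies the part of it that does. Let $G(z)=(H-z)^{-1}$ and let $P$ be the projection onto the double layer $\{x: x_1\in\{0,1\}\}$. For $\veps>0$ and $\Ima z>0$ put
\[
\nu_\veps(z)=\sum_{x\in\{0,e_1\}}\bbE\,\big\langle\delta_x,\,1_{(\veps,\infty)}\big(P\Ima G(z)P\big)\,\delta_x\big\rangle .
\]
This is the number, per unit area of the layer, of eigenvalues of $P\Ima G(z)P$ that exceed $\veps$.

\begin{theorem}\label{thm:channels}
Let $V$ be an ergodic potential on $\bbZ^d$. There is a function $\nu:\bbR\to[0,2]$ such that
\begin{equation}\label{eq:count}
\lim_{\veps\downarrow0}\,\limsup_{\eta\downarrow0}\int_\bbR|\nu_\veps(E+i\eta)-\nu(E)|\,dE=0
\end{equation}
and, for every Borel set $J$,
\begin{equation}\label{eq:sharvin}
\bbE\,\big\langle\delta_0,|Q_1|\,1_J(H)\delta_0\big\rangle=\frac1{2\pi}\int_J\nu(E)\,dE .
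\end{equation}
The same holds in each coordinate direction.
\end{theorem}

\begin{corollary}\label{cor:mult}
An ergodic operator almost surely has a ballistic state if and only if $\nu$ is nonzero on a set of positive measure for some coordinate direction. If $d\ge2$, its absolutely continuous spectrum has infinite multiplicity at almost every $E$ with $\nu(E)>0$.
\end{corollary}

For $d=1$, $\nu$ is the multiplicity of the absolutely continuous spectrum. On the line and on strips, this multiplicity is tied to Lyapunov exponents by Kotani theory \cite{kotsim}, and on the line absolute continuity is tied to conductance by Bruneau, Jak\v si\'c, Last and Pillet \cite{bjlp}. These are the closest predecessors of Theorems \ref{thm:ergodic} and \ref{thm:channels} known to us. They rely on transfer matrices of finite size.

The idea behind Theorem \ref{thm:main} is taken from \cite{breuer,bw}. On a given length scale, $H$ may be replaced by a truncated operator which is free far from the origin. One reaches the truncated operator from the free one by inserting the bumps one at a time, at the cost of a factor $1+O(\lambda_n)$ for each. The product of these factors diverges, but only the last few of them matter on the scale of the truncation. In \cite{breuer,bw} this is applied to the Christoffel--Darboux kernel. We apply it to the time that a wave packet spends at a site, and insert the result in the virial identity for $X^2$. Commutator identities of this kind are classical; see \cite{rs,dz}.

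For the ergodic theorems we use Landauer's principle that each channel carries a bounded current. It appears as the fact that the current through a hyperplane, at a fixed energy, is a difference of two projections. Such differences were used to detect absolutely continuous spectrum in \cite{abj}. We show that singular spectrum has no channels per unit area, and so carries no current.

Section 2 collects the preliminary lemmas. Theorem \ref{thm:main} is proved in Section 3 and the ergodic results in Section 4.

\section{Preliminaries}

The velocity operator $v=i[H,X]$ has matrix $v(x,y)=i(y_1-x_1)$ for $|x-y|=1$, and all its other entries vanish. It does not depend on $V$, and $\|v\|=2$. The group $e^{-itH}$ preserves the domain of $X$, and on this domain
\begin{equation}\label{eq:Xt}
X(t)=X+t\,v_t,\qquad v_t=\frac1t\int_0^tv(s)\,ds .
\end{equation}

In the first three lemmas $d=1$. We define the truncated operators on $\ell^2(\bbZ)$ by
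\[
H^{(L)}=\Delta+V1_{[-2L,2L]} .
\]
We begin with standard propagation bounds.

\begin{lemma}\label{lem:prop}
Let $g\in C_c^\infty(\bbR)$. For every $k$,
\begin{equation}\label{eq:prop}
|\langle\delta_y,e^{-isH}g(H)\delta_x\rangle|\le C_k(1+|x-y|)^{-k}\quad\text{if }|x-y|\ge6|s|,
\end{equation}
and the same bound holds without the factor $g(H)$. If $t\ge1$, $L=12t$, $|x|\le L$ and $|s|\le t$, then
\begin{equation}\label{eq:compare}
\big\|\big(e^{-isH}g(H)-e^{-isH^{(L)}}g(H^{(L)})\big)\delta_x\big\|\le C/t .
\end{equation}
\end{lemma}

\begin{proof}
The matrices $e^{\pm X}He^{\mp X}$ are bounded, and their imaginary parts have norm $2\sinh1<3$. Therefore
\[
|\langle\delta_y,e^{-isH}\delta_x\rangle|\le e^{3|s|-|x-y|}.
\]
Write $g(H)=\int\hat g(r)e^{-irH}dr$, where $\hat g$ is a Schwartz function. Splitting the integral at $|r|=|x-y|/12$ gives \eqref{eq:prop}.

The potential $H-H^{(L)}$ vanishes within distance $L$ of $x$. By Duhamel's formula,
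\[
\|(e^{-irH}-e^{-irH^{(L)}})\delta_x\|\le C|r|e^{3|r|-L}\le C te^{-6t},\qquad |r|\le2t .
\]
Splitting the integral for $g$ at $|r|=t$ gives \eqref{eq:compare}.
\end{proof}

The next lemma adds the values of the potential one by one. As in \cite{fhs}, we measure their effect in the hyperbolic metric.

\begin{lemma}\label{lem:density}
Assume \eqref{eq:hyp}, and let $J$ be an open interval with $\overline J\subset(-2,2)$. For $L\ge1$ and $|x|\le L$, the spectral measure of $\delta_x$ for $H^{(L)}$ is absolutely continuous on $J$, with density at most
\[
C\Big(\frac{L}{1+|x|}\Big)^{1/2}.
\]
The constant depends only on $V$ and $J$.
\end{lemma}

\begin{proof}
By reflection we may assume $x\ge0$. For $\Ima z>0$, let $m_y$ be the Weyl function of the restriction of $H^{(L)}$ to $\{y+1,y+2,\dots\}$. For $1\le y\le2L$,
\[
m_{y-1}=\Phi(m_y-V(y)),\qquad \Phi(m)=-\frac1{z+m}.
\]
For $y\ge\lfloor2L\rfloor$, $m_y$ equals the free Weyl function $m_*$, which is a fixed point of $\Phi$. There is $c>0$ such that $\Ima m_*\ge c$ when $\operatorname{Re}z\in J$ and $0<\Ima z\le1$. We consider only such $z$.

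Let $\rho$ be the distance in the upper half-plane defined by $|dm|/\Ima m$. Real translations preserve $\rho$, and $\Phi$ does not increase it, by the Schwarz--Pick lemma. Hence
\[
\rho(m_{y-1},m_*)\le\rho(m_y,m_*+V(y))\le\rho(m_y,m_*)+|V(y)|/c .
\]
Also $\Ima m\ge e^{-\rho(m,m_*)}\Ima m_*$. The diagonal Green function of $H^{(L)}$ at $x$ is $(V(x)-z-m_x-m_x^-)^{-1}$, where $m_x^-$ is the left Weyl function. Since $\Ima m_x^->0$, its modulus is at most
\begin{equation}\label{eq:green}
\frac1{\Ima m_x}\le\frac1c\exp\Big(\frac1c\sum_{x<y\le2L}|V(y)|\Big).
\end{equation}
By \eqref{eq:hyp}, $\sum_{r<y\le2r}|V(y)|\to0$ as $r\to\infty$. Summing over dyadic blocks, we get
\[
\sum_{x<y\le2L}|V(y)|\le C+\frac c2\log\frac{L}{1+x}.
\]
Thus \eqref{eq:green} is at most $C(L/(1+x))^{1/2}$, uniformly in $z$. The claim follows by Stieltjes inversion.
\end{proof}

The spectral measures of $H$ itself may be singular. Up to time $t$, however, $H$ inherits the Kato smoothness \cite{kato} of its truncation.

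\begin{lemma}\label{lem:time}
Assume \eqref{eq:hyp}, and let $g\in C_c^\infty(-2,2)$ be real. For $t\ge1$, $L=12t$, $|x|\le L$ and all $\phi\in\ell^2(\bbZ)$,
\[
\int_0^t|\langle\delta_x,e^{-isH}g(H)\phi\rangle|^2\,ds\le C\Big(\frac{L}{1+|x|}\Big)^{1/2}\|\phi\|^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:compare}, it is enough to prove this with $H^{(L)}$ in place of $H$. Let $\mu$ be the spectral measure of $\delta_x$ for $H^{(L)}$. The inner product then equals $\int e^{-isE}g(E)h(E)\,d\mu(E)$ for some $h$ with $\|h\|_{L^2(\mu)}\le\|\phi\|$. By Plancherel's theorem, the integral of its squared modulus over $s\in\bbR$ is $2\pi\int|gh|^2(\mu')^2dE$. Now apply Lemma \ref{lem:density} to one factor $\mu'$.
\end{proof}

For the rest of this section $V$ is ergodic and $d$ is arbitrary. We use the usual formalism of covariant operators \cite{bes}. Let $\calA$ be the von Neumann algebra of essentially bounded measurable families $A_\omega$ of operators on $\ell^2(\bbZ^d)$ that are covariant under all translations. Let $\calB\supset\calA$ consist of those covariant under the translations in $\{0\}\times\bbZ^{d-1}$. These algebras carry the faithful normal traces per unit volume and per unit area,
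\[
\tau(A)=\bbE\langle\delta_0,A\delta_0\rangle,\qquad
\Tr A=\sum_{n\in\bbZ}\bbE\langle\delta_{ne_1},A\delta_{ne_1}\rangle ,
\]
respectively. The first is finite and the second is semifinite. We write $\|A\|_p=(\Tr|A|^p)^{1/p}$ and use H\"older's inequality for these norms. Note that $\Tr P=2$. The family $\Ps$ is measurable \cite[Chapter V]{cl}, and so belongs to $\calA$. Let $\theta$ be the projection onto $\{x:x_1\ge1\}$.

\begin{lemma}\label{lem:Q}
There is a self-adjoint $Q\in\calA$, commuting with $H$, such that almost surely $v_t\to Q$ strongly as $t\to\pm\infty$. If $A\in\calA$ commutes with $H$, then $\tau(Av)=\tau(AQ)$.

Let $\Pi_+,\Pi_-,\Pi_0$ be the spectral projections of $Q$ for $(0,\infty)$, $(-\infty,0)$, $\{0\}$. Almost surely the operators
\begin{equation}\label{eq:sides}
(1-\theta)e^{\mp itH}\Pi_\pm,\qquad \theta e^{\pm itH}\Pi_\pm,\qquad 1_{\{|x_1|>ct\}}e^{-itH}\Pi_0\quad(c>0)
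\end{equation}
tend strongly to zero as $t\to+\infty$.
\end{lemma}

\begin{proof}
The automorphisms $A\mapsto A(t)$ of $\calA$ preserve $\tau$. By the mean ergodic theorem in $L^2(\calA,\tau)$, $v_t$ converges as $t\to\pm\infty$ to one and the same invariant element $Q$. It is self-adjoint and $\|Q\|\le2$. If $A$ commutes with $H$, then $\tau(Av)=\tau(Av_t)\to\tau(AQ)$.

Lance's theorem \cite{lance} says the following. Suppose an automorphism $\alpha$ of a von Neumann algebra preserves a faithful normal state $\tau$. Then for each element $a$ there is an element $\hat a$ such that, for every $\veps>0$, some projection $p$ with $\tau(1-p)\le\veps$ satisfies $\|(n^{-1}\sum_{k<n}\alpha^k(a)-\hat a)p\|\to0$. We apply it to $a=v_1$ and $\alpha(A)=A(1)$. The averages are $v_n$, so $\hat a=Q$. Since $\|v_t-v_{\lfloor t\rfloor}\|=O(1/t)$,
\[
\bbE\limsup_{t\to\infty}\|(v_t-Q)\delta_x\|^2\le16\,\bbE\|(1-p)\delta_x\|^2\le16\veps
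\]
for all $x$. This proves almost sure strong convergence. Negative times are treated in the same way.

By \eqref{eq:Xt}, $X(t)/t\to Q$ in the strong resolvent sense as $t\to\pm\infty$. Hence $\|h(X/t)e^{-itH}\phi\|\to\|h(Q)\phi\|$ for bounded continuous $h$. Take $0\le h\le1$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[\delta,\infty)$. Then $1-\theta\le h(X/t)$ for $t>0$ and $\theta\le h(X/t)$ for $t<0$, while $h(Q)\Pi_+\to0$ strongly as $\delta\to0$. This proves the claims for $\Pi_+$, and those for $\Pi_-$ are symmetric. For $\Pi_0$, take $h(0)=0$ and $h=1$ outside $(-c,c)$.
\end{proof}

For $z=E+i\eta$ with $\eta>0$, write $G=G(z)$ and define
\[
Y=\sqrt\eta\,GP,\qquad U=1+2i\eta G,\qquad K=\theta-U\theta U^* .
\]
Then $U=(H-\bar z)G$ is unitary, $U^*Y=\sqrt\eta\,G^*P$, and $Y^*Y=P\Ima G\,P$. If $D$ is bounded and independent of $E$, Plancherel's theorem gives
\begin{equation}\label{eq:planch}
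\int_\bbR\eta\|DG\phi\|^2dE=2\pi\int_0^\infty e^{-2s}\|De^{-isH/\eta}\phi\|^2ds .
\end{equation}
The same identity holds with $G^*$ and $e^{isH/\eta}$. In particular,
\begin{equation}\label{eq:Y}
\int_\bbR\|Y\|_2^2\,dE=2\pi .
\end{equation}
Finally, let $j=i[H,\theta]$ be the current through the hyperplane. It satisfies $j=PjP$ and $\|j\|=1$.

\begin{lemma}\label{lem:flux}
We have $K=2YjY^*$, $\|K\|\le1$ and $\|K\|_1\le2$. If $A\in\calA$ commutes with $H$, then
\begin{equation}\label{eq:flux}
\Tr(AK)=2\tau(AQ\Ima G).
\end{equation}
\end{lemma}

\begin{proof}
From $[H,\theta]=(H-z)\theta-\theta(H-\bar z)+2i\eta\theta$ we obtain
\[
2\eta\,GjG^*=2i\eta(\theta G^*-G\theta)-4\eta^2G\theta G^*=\theta-U\theta U^* .
\]
A difference of two orthogonal projections has norm at most one. The range of $K$ is contained in that of $Y$, whose range projection has trace at most $\Tr P=2$. Thus $\|K\|_1\le2$.

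For any $A'\in\calA$, covariance gives
\[
\Tr(A'j)=i\,\bbE\big(A'(e_1,0)-A'(0,e_1)\big)=\tau(A'v).
\]
Apply this to $A'=\eta G^*AG=A\Ima G$. By cyclicity $\Tr(AK)=2\Tr(A'j)$, and by Lemma \ref{lem:Q} $\tau(A'v)=\tau(A'Q)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $Z_t=t^{-2}X(t)^2$. The main step is to show that
\begin{equation}\label{eq:goal}
Z_t\psi\to(4-H^2)\psi\quad\text{for }\psi=f(H)\delta_{x_0},\quad f\in C_c^\infty(-2,2),\ x_0\in\bbZ .
\end{equation}
By \eqref{eq:prop}, $e^{-isH}\psi$ decays faster than any power of $|x|$, locally uniformly in $s$. This justifies the computations with $X$ below.

Let $D=i[H,X^2]=Xv+vX$. Since $[\Delta,v]=0$ and $v^2=4-\Delta^2$,
\[
i[H,D]=2(4-H^2)+B,\qquad B=2(\Delta V+V\Delta+V^2)+i[V,D].
\]
Taylor's formula gives
\begin{equation}\label{eq:taylor}
X(t)^2\psi=X^2\psi+tD\psi+t^2(4-H^2)\psi+\xi_t,
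\end{equation}
where
\[
\xi_t=\int_0^t(t-s)\,e^{isH}Be^{-isH}\psi\,ds .
\]
We have to prove that $\|\xi_t\|=o(t^2)$. Choose a real $g\in C_c^\infty(-2,2)$ that equals $1$ on the support of $f$, so that $g(H)\psi=\psi$.

Consider first $(1-g(H))\xi_t$. We have
\[
(1-g(H))X^2e^{-itH}\psi=[X^2,g(H)]e^{-itH}\psi .
\]
The commutator has matrix $(x^2-y^2)\langle\delta_x,g(H)\delta_y\rangle$, and $|x^2-y^2|\le|x-y|^2+2|x-y||y|$. By \eqref{eq:prop} with $s=0$, and then \eqref{eq:Xt}, the vector above has norm at most $C\|(1+|X|)e^{-itH}\psi\|=O(t)$. Applying $1-g(H)$ to \eqref{eq:taylor}, we conclude that
\begin{equation}\label{eq:off}
\|(1-g(H))\xi_t\|=O(t).
\end{equation}

We now estimate $g(H)\xi_t$. The matrix $B$ is Hermitian and tridiagonal, and
\[
b(x):=\sum_y|B(x,y)|\le C\sum_{|y-x|\le1}(1+|y|)|V(y)| .
\]
By \eqref{eq:hyp}, $\sum_{|x|\le L}b(x)=o(L)$. A dyadic decomposition then gives
\begin{equation}\label{eq:b}
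\sum_{|x|\le L}b(x)\Big(\frac L{1+|x|}\Big)^{1/2}=o(L).
\end{equation}
Let $L=12t$ and $B_L=1_{[-L,L]}B1_{[-L,L]}$. The entry $(x,y)$ of $B-B_L$ is $O(1+|y|)$, and vanishes unless $|y|>L-1$ and $|x-y|\leq 1$. By \eqref{eq:prop}, $\|(B-B_L)e^{-isH}\psi\|=O(1/t)$ uniformly for $0\le s\le t$. So replacing $B$ by $B_L$ changes $\xi_t$ by $O(t)$.

Let $\|\phi\|=1$, and write $\phi_s=e^{-isH}g(H)\phi$ and $\psi_s=e^{-isH}g(H)\psi$. The Cauchy--Schwarz inequality gives
\begin{align*}
\Big|\int_0^t(t-s)\langle\phi_s,B_L\psi_s\rangle\,ds\Big|
&\le t\Big(\sum_{|x|\le L}b(x)\int_0^t|\phi_s(x)|^2ds\Big)^{1/2}\\
&\qquad\times\Big(\sum_{|x|\le L}b(x)\int_0^t|\psi_s(x)|^2ds\Big)^{1/2}.
\end{align*}
By Lemma \ref{lem:time} and \eqref{eq:b}, the right side is $o(t^2)$, uniformly in $\phi$. Hence $\|g(H)\xi_t\|=o(t^2)$. Together with \eqref{eq:off}, this proves \eqref{eq:goal}.

Next, let $Z=w(H)^2$. We claim that
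\begin{equation}\label{eq:src}
(Z_t+1)^{-1}\to(Z+1)^{-1}\quad\text{strongly}.
\end{equation}
For $\psi$ as in \eqref{eq:goal},
\[
(Z_t+1)^{-1}(Z+1)\psi-\psi=(Z_t+1)^{-1}(Z-Z_t)\psi\to0 .
\]
The vectors $(Z+1)\psi$ span a dense subspace of the range of $1_{(-2,2)}(H)$, so \eqref{eq:src} holds on that range. If $u$ is any eigenvector of $H$, then
\begin{equation}\label{eq:eigen}
\|(Z_t+1)^{-1}u-u\|=\|(t^{-2}X^2+1)^{-1}u-u\|\to0 .
\end{equation}
Since $w>0$ on $(-2,2)$, these two statements exclude eigenvalues in $(-2,2)$. By \eqref{eq:hyp}, $V(x)\to0$, so the spectrum outside $(-2,2)$ is countable. The corresponding subspace is therefore spanned by eigenvectors, and $Z$ vanishes on it. Thus \eqref{eq:eigen} completes the proof of \eqref{eq:src}.

It follows from \eqref{eq:src} that $\min(Z_t^{1/2},r)\to w(H)$ strongly for each $r\ge2$. If $\psi$ is finitely supported, then $\sup_{t\ge1}\|Z_t\psi\|<\infty$ by Lemma \ref{lem:prop}, and
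\[
\big\|\big(Z_t^{1/2}-\min(Z_t^{1/2},r)\big)\psi\big\|\le\|Z_t\psi\|/r .
\]
Letting $t\to\infty$ and then $r\to\infty$ gives \eqref{eq:speed} for such $\psi$. Finally, \eqref{eq:Xt} implies $\|Z_t^{1/2}\psi\|\le t^{-1}\|X\psi\|+2\|\psi\|$, which extends \eqref{eq:speed} to the domain of $X$.
\end{proof}

\section{Proof of Theorems \ref{thm:ergodic} and \ref{thm:channels}}

It is enough to treat the first coordinate, with $Q_1=Q$ given by Lemma \ref{lem:Q}. Put $S=\Pi_+-\Pi_-$, so that $SQ=|Q|$ and $S^2=1-\Pi_0$. Fix a compact interval $I$ whose interior contains the spectrum of $H$. For $\veps>0$ let
\[
\gamma_\veps(r)=\min(1,r/\veps).
\]
This function is concave on $[0,\infty)$ and dominates $1_{(\veps,\infty)}$ there.

\begin{proof}[Proof of Theorem \ref{thm:ergodic}]
The convergence follows from Lemma \ref{lem:Q} and \eqref{eq:Xt}. It remains to show that $Q\Ps=0$. For each $\omega$, $\Ps$ is a spectral projection of $H$, so it commutes with $Q$.

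Let $W=\Ps Y$ and $F=1_{(\veps,\infty)}(WW^*)$. By the polar decomposition and Jensen's inequality,
\[
\Tr F=\Tr1_{(\veps,\infty)}(W^*W)\le\Tr\gamma_\veps(W^*W)\le2\,\bbE\,\gamma_\veps\big(\langle\delta_0,\Ps\Ima G\,\delta_0\rangle\big).
\]
For each $\omega$, the argument of $\gamma_\veps$ on the right is $\pi$ times the Poisson integral of a singular measure. It tends to zero as $\eta\downarrow0$ for Lebesgue almost every $E$. By Fubini's theorem and bounded convergence,
\begin{equation}\label{eq:F}
\lim_{\eta\downarrow0}\int_I\Tr F\,dE=0 .
\end{equation}
On the other hand, $W^*(1-F)W\le\veps P$, so $\|(1-F)W\|_2^2\le2\veps$. By Lemma \ref{lem:flux}, $\Ps K=2WjY^*$ has norm at most one. Therefore
\[
\|\Ps K\|_1\le\|F\Ps K\|_1+2\|(1-F)WjY^*\|_1\le\Tr F+2\sqrt{2\veps}\,\|Y\|_2 .
\]
By \eqref{eq:F} and \eqref{eq:Y}, $\limsup_{\eta\downarrow0}\int_I\|\Ps K\|_1dE\le C\sqrt\veps$. Since $\veps$ is arbitrary, this limit is zero. Now \eqref{eq:flux} with $A=S\Ps$ gives
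\[
2\pi\,\tau(|Q|\Ps)=\lim_{\eta\downarrow0}\int_I2\tau(|Q|\Ps\Ima G)\,dE=\lim_{\eta\downarrow0}\int_I\Tr(S\Ps K)\,dE=0 .
\]
As $|Q|\Ps\ge0$ and $\tau$ is faithful, $Q\Ps=0$ almost surely.
\end{proof}

For Theorem \ref{thm:channels} we need two more facts. States of zero velocity contribute no channels, and the remaining channels are not reflected at the hyperplane. The first is a version, per unit area, of Guarneri's counting argument \cite{guarneri,last}. The second plays the role of the reflectionless property in Kotani theory.

\begin{lemma}\label{lem:channels}
As $\eta\downarrow0$,
\begin{equation}\label{eq:two}
\int_I\|\Pi_0Y\|_1\,dE\to0\qquad\text{and}\qquad\int_I\|(K-S)Y\|_1\,dE\to0 .
\end{equation}
\end{lemma}

\begin{proof}
For $a>0$ let $G_a=(H-iaP-z)^{-1}$. Then
\begin{equation}\label{eq:diss}
\Ima G_a=G_a(\eta+aP)G_a^*\ge aG_aPG_a^* .
\end{equation}
This gives $a\|PG_aP\|^2\le\|PG_aP\|$, and so $\|PG_aP\|\le1/a$. The function $z\mapsto\langle\phi,G_a\phi\rangle$ is a Herglotz function asymptotic to $-\|\phi\|^2/z$ at infinity, so $\int\langle\phi,\Ima G_a\phi\rangle\,dE=\pi\|\phi\|^2$. Hence, by \eqref{eq:diss}, any $D\in\calB$ that is independent of $E$ satisfies
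\begin{equation}\label{eq:smooth}
\int_\bbR\|DG_aP\|_2^2\,dE=\int_\bbR\|PG_a^*D^*\|_2^2\,dE\le\frac\pi a\|D\|_2^2 .
\end{equation}

Put $\Gamma=P+iaPG_aP$. Then $\|\Gamma\|\le2$, and $Y\Gamma=\sqrt\eta\,G_aP$ by the resolvent identity. For $\delta>0$, let $\chi$ be the projection onto $\{x:|x_1|\le\delta/\eta\}$. We decompose
\[
\Pi_0Y=\Pi_0Y(P-\Gamma)+\sqrt\eta\,\chi\Pi_0G_aP+(1-\chi)\Pi_0Y\Gamma .
\]
By \eqref{eq:Y} and \eqref{eq:smooth}, the first two terms satisfy
\begin{align*}
\int_\bbR\|\Pi_0Y(P-\Gamma)\|_1\,dE&\le a\int_\bbR\|Y\|_2\|PG_aP\|_2\,dE\le2\pi\sqrt a,\\
\int_\bbR\|\sqrt\eta\,\chi\Pi_0G_aP\|_2^2\,dE&\le\frac{\pi\eta}a\Tr\chi\le\frac\pi a(2\delta+\eta).
\end{align*}
For the third term, apply \eqref{eq:planch} with $\phi=\Pi_0\delta_x$, $x\in\{0,e_1\}$. For fixed $s$ the integrand tends to zero, by \eqref{eq:sides} with $t=s/\eta$ and $c=\delta/s$. By dominated convergence, $\int\|(1-\chi)\Pi_0Y\|_2^2\,dE\to0$.

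Since $\|AP\|_1\le\sqrt2\,\|AP\|_2$ for all $A\in\calB$, and $I$ is bounded, we obtain
\[
\limsup_{\eta\downarrow0}\int_I\|\Pi_0Y\|_1\,dE\le2\pi\sqrt a+C\sqrt{\delta/a}.
\]
Letting $\delta\to0$ and then $a\to0$ proves the first limit in \eqref{eq:two}.

For the second limit, use the fact that $U$ commutes with $\Pi_\pm$ to write
\begin{align*}
(K-S)\Pi_+Y&=-(1-\theta)\Pi_+Y-U\theta\,\Pi_+U^*Y,\\
(K-S)\Pi_-Y&=\theta\,\Pi_-Y+U(1-\theta)\Pi_-U^*Y .
\end{align*}
Recall that $Y=\sqrt\eta\,GP$ and $U^*Y=\sqrt\eta\,G^*P$. By \eqref{eq:planch}, its analog for $G^*$, and \eqref{eq:sides}, the integral over $E$ of $\|\cdot\|_2^2$ tends to zero for each of the four terms on the right. Hence so does the integral of $\|\cdot\|_1$ over $I$. Finally, $\|(K-S)\Pi_0Y\|_1\le2\|\Pi_0Y\|_1$, which is covered by the first limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:channels}]
By \eqref{eq:flux}, $\Tr(SK)=2\tau(|Q|\Ima G)$ is the Poisson integral, at $z$, of the positive measure $J\mapsto2\pi\tau(|Q|1_J(H))$. It is at most $\|K\|_1\le2$. The measure therefore has a density $\nu$ with values in $[0,2]$, which is \eqref{eq:sharvin}. Moreover,
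\begin{equation}\label{eq:L1}
\lim_{\eta\downarrow0}\int_\bbR|\Tr(SK)-\nu(E)|\,dE=0 .
\end{equation}

Now let $F=1_{(\veps,\infty)}(YY^*)$. Then $\Tr F=\nu_\veps(z)$ and $\|(1-F)Y\|_2^2\le2\veps$. We can also write $F=YR$, where $R=Y^*(YY^*)^{-1}F$ has norm at most $\veps^{-1/2}$. Since $S^2=1-\Pi_0$,
\[
\Tr(SK)-\nu_\veps(z)=\Tr\big(SK(1-F)\big)+\Tr\big(S(K-S)F\big)-\Tr(\Pi_0F).
\]
Using $K=2YjY^*$ in the first term and $F=YR$ in the other two, we get
\[
|\Tr(SK)-\nu_\veps(z)|\le2\sqrt{2\veps}\,\|Y\|_2+\veps^{-1/2}\big(\|(K-S)Y\|_1+\|\Pi_0Y\|_1\big).
\]
By \eqref{eq:Y}, Lemma \ref{lem:channels} and \eqref{eq:L1},
\[
\limsup_{\eta\downarrow0}\int_I|\nu_\veps(E+i\eta)-\nu(E)|\,dE\le C\sqrt\veps .
\]
For $E\notin I$ we have $\nu(E)=0$ and $\|\Ima G\|\le C\eta$, so $\nu_\veps(E+i\eta)=0$ there once $\eta$ is small. This proves \eqref{eq:count}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mult}]
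By Theorem \ref{thm:ergodic}, a ballistic state exists exactly when some $Q_k$ is nonzero. This event is translation invariant, so it has probability zero or one. Since $\tau$ is faithful, the first statement follows from \eqref{eq:sharvin}.

For almost every $E$, almost surely, all matrix elements of $G(E+i\eta)$ have finite limits as $\eta\downarrow0$. The multiplicity $m(E)$ of the absolutely continuous spectrum is the rank of the infinite matrix $\Ima G(E+i0)$. By ergodicity it is almost surely constant. Let $P_\ell$ be the projection onto $\{0,1\}\times\{1,\dots,\ell\}^{d-1}$, and let $\tr$ be the ordinary trace. Covariance, and Jensen's inequality in an eigenbasis of $P_\ell\Ima G\,P_\ell$, give
\[
\nu_\veps(z)\le\ell^{1-d}\,\bbE\tr\big(P_\ell\,\gamma_\veps(Y^*Y)P_\ell\big)\le\ell^{1-d}\,\bbE\tr\gamma_\veps(P_\ell\Ima G\,P_\ell).
\]
Thus $\limsup_{\eta\downarrow0}\nu_\veps(E+i\eta)\le\ell^{1-d}m(E)$ for every $\ell$. If $d\ge2$ and $m(E)<\infty$, it follows that $\nu_\veps(E+i\eta)\to0$. By \eqref{eq:count}, $\nu$ vanishes almost everywhere on the set where $m$ is finite.
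\end{proof}

\end{document}
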